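\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\p}{\partial}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\be}{\mathbf e}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\begin{document}

\title[Shock development for multidimensional systems]
{Shock Development for Multidimensional\\ Systems of Conservation Laws\\ with Real-Analytic Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
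Consider a real-analytic system of conservation laws in any number of space dimensions, and a solution whose gradient blows up through a nondegenerate analytic cusp in an extreme characteristic family. Assume that the characteristic speeds have constant multiplicity near the directions normal to the cusp locus.

It is proved that the solution continues as a piecewise analytic weak solution, with a Lax shock that issues from the cusp locus with zero initial strength. No symmetry and no multidimensional stability condition is assumed. Consequently, shocks form and develop for an open set of analytic initial data. This applies to fast shocks in ideal magnetohydrodynamics and to the fastest shocks in nonlinear elasticity.

The proof treats the cusp locus as the initial locus of a singular nonlinear \textsc{pde}, as Bryant treated the fixed locus of an invariant special Lagrangian submanifold.
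\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Conservation laws and shocks}
Write $q=(t,x,y)$, where $y$ lies in $\R^{d-1}$ or in a torus $\T^{d-1}$. Consider a real-analytic system
\begin{equation}\label{eq:law}
\p_tF^t(U,q)+\p_xF^x(U,q)+\p_y\cdot F^y(U,q)=S(U,q),\qquad U\in\R^n,
\end{equation}
with $D_UF^t$ invertible. For classical solutions it takes the form
\begin{equation}\label{eq:quasi}
U_t+A(U,q)U_x+B(U,q)\cdot U_y=H(U,q).
\end{equation}
The only structural hypothesis is the following.
\begin{itemize}
\item[(H)] For $(U,q)$ near the values considered and $\omega\in\R^{d-1}$ near $0$, the matrix $A-\omega\cdot B$ is diagonalizable, with real eigenvalues $\lambda_0<\dots<\lambda_m$ of constant multiplicities. Moreover $m\ge1$ and $\lambda_0$ is simple.
\end{itemize}
The eigenvalues $\lambda_k(U,q,\omega)$ and the spectral projections $\Pi_k(U,q,\omega)$ are then analytic.

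A hypersurface $x=\varphi(t,y)$, with states $U_l\ne U_r$ on its left and right, is a \emph{Lax shock} of the family $\lambda_0$ if
\begin{gather}
[F^x]-\varphi_t[F^t]-\varphi_y\cdot[F^y]=0,\label{eq:RH}\\
\lambda_0(U_l,q,\varphi_y)>\varphi_t>\lambda_0(U_r,q,\varphi_y),
\qquad \varphi_t<\lambda_1(U_r,q,\varphi_y).\label{eq:Lax}
\end{gather}
The reflection $x\mapsto-x$ exchanges the two extreme families, so it is enough to discuss $\lambda_0$.

\subsection{The development problem}
Majda \cite{Ma} showed how to propagate a uniformly stable shock that is already present in the data. Weak shocks were treated by Francheteau and M\'etivier \cite{FM}, and piecewise analytic data by Harabetian \cite{Ha}. A smooth solution, however, typically breaks down while it is still continuous, with a cube-root singularity along a locus of codimension two in spacetime. The \emph{shock development problem} is to construct the shock that grows out of this locus, together with the flow behind it.

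\subsubsection{One space variable}
Lebaud \cite{Le} solved the problem for the $p$-system. Gas dynamics was treated in spherical symmetry by Yin \cite{Yi} and by Christodoulou and Lisibach \cite{CL}, and in azimuthal symmetry by Buckmaster, Drivas, Shkoller and Vicol \cite{BDSV}. The last of these papers also describes the weak singularities that are born with the shock. For other one-dimensional systems, see \cite{DY,CWX}.

\subsubsection{Several space variables}
Without symmetry, Yin and Zhu \cite{YZ} treated a scalar law. Christodoulou \cite{Ch} solved the restricted problem for fluids, in which the jumps of entropy and vorticity are ignored. The classical solution of the Euler equations near the singular locus is described in \cite{AS1,AS2,SV}. These works on fluids rest on the acoustical geometry of the Euler equations. No construction appears to be known for general systems, or for systems with several wave speeds such as magnetohydrodynamics and elastodynamics.

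\subsection{Results}
This article solves the development problem in the real-analytic category, for the extreme families of every system that satisfies (H).

As in \cite{Ch}, the datum is the prior solution, written in coordinates that unfold its singularity. When this datum is analytic, a shock and $m$ characteristic fronts issue from the singular locus. The solution is analytic between them and continuous across the characteristic fronts (Theorem~\ref{thm:exist}). It is unique in the class in which it is constructed (Theorem~\ref{thm:unique}). Moreover, all data close to a nondegenerate plane simple wave, in a suitable analytic norm, lead to such a singularity and then to a shock (Theorem~\ref{thm:data}).

Nothing is claimed for merely smooth data, for intermediate families, or about uniqueness among all entropy solutions.

\subsection{Sources of the method}
The plan comes from Bryant's construction \cite{Br} of special Lagrangian submanifolds through a prescribed fixed locus. There one starts from the locus on which the equation degenerates and subtracts a leading term found by solving an algebraic equation. In the equation for the remainder, all derivatives along the locus carry a positive power of the distance to it. A theorem of G\'erard and Tahara \cite{GT} then gives convergence, whatever the type of the equation.

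The same structure is present here, with a cubic as the algebraic equation. This is why no energy estimate is needed. The theorem of \cite{GT} does not itself apply, since there are $m+1$ free boundaries across which the solution need not be analytic. Its substitute is proved in \S\ref{sec:model}, using weighted norms in the tradition of Nagumo and Nishida (see \cite{Ni,Wa}). The unfolded equations in \S\ref{sec:form} are a form of Alinhac's blow-up system \cite{Al}.

\section{Cusps}

\subsection{The prior solution}
Let $P=\{t=x=0\}$. An \emph{analytic cusp} along $P$ is a pair of real-analytic functions $X(t,u,y)$ and $\bar U(t,u,y)$, defined near $\{t=u=0\}$, such that:
\begin{enumerate}
\item at $t=u=0$ one has $X=X_u=X_{uu}=0$, $X_{uuu}>0>X_{tu}$, and $\bar U_u\ne0$;
\item the relation $U(t,X,y)=\bar U$ defines a solution of \eqref{eq:quasi} wherever $X_u\ne0$;
\item (H) holds at the states $U_P(y)=\bar U(0,0,y)$, and $X_t=\lambda_0$ at $t=u=0$.
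\end{enumerate}
By the chain rule and continuity,
\begin{equation}\label{eq:chain}
X_u(\bar U_t+B\cdot\bar U_y-H)+(A-X_y\cdot B-X_t)\bar U_u=0.
\end{equation}
Thus, on the hypersurface $X_u=0$, the vector $\bar U_u$ is an eigenvector with eigenvalue $X_t=\lambda_0(\bar U,q,X_y)$. At $t=u=0$ the field $\p_u$ is tangent to this hypersurface and $X_u=X_{uy}=0$. Hence $X_{tu}=D_U\lambda_0\cdot\bar U_u$ there.

\subsection{Normalization}\label{ssec:norm}
Let $\kappa_k(y)$, $\pi_k(y)$ and $\be(y)$ be the values of $\lambda_k$, $\Pi_k$ and $\bar U_u$ on $P$, with $\omega=0$. Replace $x$ by $x-\kappa_0t$, and then multiply $t$, $x$, $u$ by suitable positive functions of $y$. This achieves
\begin{equation}\label{eq:normal}
\begin{gathered}
X=u^3-tu+O(u^4+t^2),\qquad D_U\lambda_0\cdot\be=-1,\\
0=\kappa_0<1=\kappa_1<\dots<\kappa_m.
\end{gathered}
\end{equation}
The form \eqref{eq:law} is preserved. So is (H): adding a small multiple of $dy$ to $dt$ replaces the equation $\lambda=\lambda_k(\omega)$ by one of the form $\lambda=\lambda_k(\omega+\lambda\omega')$ with $\omega'$ small, and the implicit function theorem applies.

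For $t\le0$ the equation $X=x$ has a single small real root $u$. For $t>0$, the function $X(t,\cdot,y)$ has two critical values, asymptotic to $\pm2(t/3)^{3/2}$. Let $U^-$ and $U^+$ be the solutions given by the smallest and the largest small real root. They are analytic for $x<t^{3/2}/3$ and for $x>-t^{3/2}/3$, respectively.

The continuation will equal $U^-$ to the left of a shock $x=\varphi_0$, and $U^+$ to the right of a characteristic front $x=\varphi_m$. It has to be found in the wedge between them.

\subsection{Coordinates on the wedge}\label{ssec:coord}
The model wedge is $x=v^3-tv$, with $\sqrt t\le v\le(\kappa_mt)^{1/3}$. Define $z,\sigma,\zeta,\eta$ by
\begin{equation}\label{eq:tv}
t=e^{(\sigma-9z)/4},\quad v=e^{-(\sigma+3z)/4},\quad
\zeta=\frac{v^3}{t}=e^{-\sigma},\quad \eta=\frac t{v^2}=e^{3(\sigma-z)/4}.
\end{equation}
Then $\eta\zeta=v$, the model shock is $\sigma=z$, and $P$ is at $z=\infty$.

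Put $I=[1-m,2]$, $r_0=2$, and $r_k=1-k$ for $1\le k\le m$. Let $\sigma=\sigma(z,r,y)$, for $r\in I$, be linear in $r$ between consecutive integers, with
\begin{equation}\label{eq:sigma}
\sigma|_{r=r_k}=-\log\kappa_k(y)\ \ (k\ge1),\qquad
\sigma|_{r=1}=\log z,\qquad \sigma|_{r=2}=z.
\end{equation}
The independent variables will be $(z,r,y)$. Of these, $z$ and $y$ will be complex and $r$ will be real. In these variables set
\[
E=\p_z,\qquad \nabla=(E,\p_y),\qquad \p=\sigma_r^{-1}\p_r .
\]
The coordinate fields of $(t,v)$, at fixed $y$, are given by
\begin{equation}\label{eq:fields}
t\p_t=-\tfrac13(E-\sigma_z\p)+\p,\qquad v\p_v=-\tfrac13(E-\sigma_z\p)-3\p .
\end{equation}
The model characteristic fields are $t\p_t$ for $k=0$ and $v\p_v+(3\zeta/\kappa_k)\,t\p_t$ for $k\ge1$. They are multiples of
\begin{equation}\label{eq:Dk}
D_k=E+b_k\p,\qquad b_k=c_k-\sigma_z,\qquad c_k=9\,\frac{\kappa_k-\zeta}{\kappa_k+3\zeta}.
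\end{equation}
Note that $c_0=-3$, and that $b_k$ vanishes at $r=r_k$ for $k\ge1$. Direct computation gives
\begin{equation}\label{eq:ident}
\begin{gathered}
D_k\log t=-\frac{9\zeta}{\kappa_k+3\zeta},\qquad D_0\eta=-3\eta,\\
[\p,D_k]=(\p c_k)\,\p,\qquad D_k\log\bigl(t(\kappa_k+3\zeta)\bigr)=-\p c_k .
\end{gathered}
\end{equation}

\begin{remark}[The choice of complex domain]
The $\lambda_0$-characteristic that meets the shock at time $t$ crosses the other fronts at times comparable to $t^{3/2}$. A sector in the $t$-plane is not preserved by $t\mapsto t^{3/2}$, but a sector in the plane of $\log t$ is. For this reason $z$, rather than $t$, will range over a sector.
\end{remark}

\section{The model equations}\label{sec:model}

\subsection{Complex characteristics}
Fix a compact set $Q$ of real values of $y$. Put
\[
\Theta=\max\{|\arg z|,\ C_0\dist(y,Q)\},
\]
and let $\varpi_0=1$, $\varpi_k=|r-r_k|$ for $k\ge1$, and $\varpi=\min_{k\ge1}\varpi_k$.

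\begin{lemma}\label{lem:dir}
Let $C_0$ be large and $\delta>0$ small. For $\Theta<2\delta$, $|z|$ large, and nonintegral $r\in I$, the following hold uniformly.
\begin{enumerate}
\item $|\eta|\le1$, and the functions $\zeta$, $ve^{3z/4}$, $\nabla\sigma$, $1/\sigma_r$, $\sigma_r/z$, $\nabla\sigma_r/\sigma_r$, $b_k$ and $\varpi_k/b_k$ are bounded. So is $1/(\kappa_k+3\zeta)$ for $k\ge1$.
\item $|\arg(\pm\sigma_r/b_k)|\le\Theta+C|z|^{-1/2}$, where $\pm$ is the sign of $r-r_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Either $\zeta$ has small argument ($r<1$), or $|\zeta|\le1/|z|$ ($r>1$). Given this, only the bound on $\varpi_k/b_k$ and (2) are not immediate from \eqref{eq:tv} and \eqref{eq:sigma}.

For $r<0$ one has $b_0=-3$. The functions $\sigma_r$ and $b_k/(r-r_k)$, $k\ge1$, are independent of $z$ and holomorphic in $y$. They are bounded together with their reciprocals, and positive for real $y$. Their arguments are therefore $O(\dist(y,Q))$.

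For $0<r<1$ one has $\sigma=r\log z$. Write $\sigma=s+is'$ and $\alpha=|s'|/s=|\arg z|/\log|z|$. Then $|\arg\sigma_r|\le\alpha$ and
\[
|\im\zeta|\le\alpha se^{-s}\le\alpha,\qquad \re(1-\zeta)\ge1-e^{-s}\ge se^{-s}.
\]
Thus $|\arg(1-\zeta)|\le\alpha$. It follows, for $k\ge1$, that $|\arg c_k|\le C(\alpha+\dist(y,Q))$ and $|c_k|\ge\varpi_k/C$. Also $\sigma_z=r/z=O(c_k/z)$ for all $k$. This gives both claims when $C_0$ and $|z|$ are large.

For $1<r<2$ one has $\sigma_r=z-\log z$, $b_0=-2-r+O(1/z)$, and $b_k=10-r+O(1/z)$ for $k\ge1$.
\end{proof}

Fix $C_0$ and $\delta$ so that, in addition, all the data extend holomorphically to $C_0\dist(y,Q)\le2\delta$. For a large parameter $K$, let
\[
\varrho=\delta-K(\re z)^{-1/4}-\Theta,\qquad \Omega=\{(z,y):\re z>0,\ \varrho>0\}.
\]
On $\Omega$ one has $\re z>(K/\delta)^4$. From now on, constants do not depend on $K$, and $o(1)$ refers to $K\to\infty$.

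Each point of $\Omega$ is the center of a polydisc on which Lemma~\ref{lem:dir} holds, with radius $|z|/C$ in $z$ and $1/C$ in $y$. Hence the bounded functions in that lemma have bounded $\nabla$-derivatives of every order on $\Omega$. Moreover $\log(\pm b_k/\sigma_r)$ has bounded imaginary part on these polydiscs. So its gradient
\begin{equation}\label{eq:p}
p=(p_z,p_y)=\nabla\log(\pm b_k/\sigma_r)
\end{equation}
is bounded on $\Omega$ with all its $\nabla$-derivatives, and $|p_z|\le C/|z|$.

The \emph{backward $k$-characteristic} from a point with $r\neq r_k$ is the curve on which $y$ is constant, $r$ moves away from $r_k$, and $dz/dr=\sigma_r/b_k$. Along it, $dV=(D_kV)\,dz$ for functions $V$ holomorphic in $z$. Parametrize it by the arc length $s$ of its $z$-component.

\begin{lemma}\label{lem:char}
For large $K$, a backward characteristic starting over $\Omega$ stays over $\Omega$ and reaches an end of $I$. Along it, almost everywhere,
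\begin{equation}\label{eq:mono}
\frac{d\re z}{ds}\ge\frac12,\qquad \frac{d\varrho}{ds}\ge(\re z)^{-5/4}.
\end{equation}
Furthermore $|t(s)|\le C|t(0)|$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:dir}, $|\arg z'|\le\Theta+C|z|^{-1/2}$, which gives the first inequality. Since $(\arg z)'=|z|^{-1}\sin(\arg z'-\arg z)$, it also gives $\Theta'\le C|z|^{-3/2}$. Therefore
\[
\varrho'\ge\tfrac18K(\re z)^{-5/4}-C|z|^{-3/2},
\]
which gives the second. The curve reaches an end of $I$ because $|dz/dr|\le C|z|/\varpi_k$.

By \eqref{eq:ident}, $|t|$ decreases when $k=0$ or $r<1$. When $k\ge1$ and $r>1$, one has $|d\log t/dr|\le C|\zeta z|\le C$.
\end{proof}

The inequalities \eqref{eq:mono} also hold on the horizontal rays $z_0+s$, $s\ge0$. Take $\varrho$ as the variable of integration. On either kind of curve, for $\gamma>0$, $N\ge0$ and $\nu\in\{0,\frac12,\frac32\}$, this yields
\begin{equation}\label{eq:int}
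\int|z|^Ne^{-\gamma\re z}\varrho^{-\nu}\,ds\le
C|z_0|^{N+2}e^{-\gamma\re z_0}\varrho_0^{-\max(\nu-1,0)},
\end{equation}
where the subscript $0$ denotes the starting point.

\subsection{Function spaces}
For $j\ge-1$, let $\cH^j$ consist of the functions on $\Omega\times(I\setminus\mathbb Z)$ that are continuous, holomorphic in $(z,y)$, and have finite norm
\[
\|f\|_j=\sum_{0\le i\le j}\sup|\nabla^if|+\sup\varrho^{1/2}|\nabla^{j+1}f|.
\]
The same notation is used on subintervals of $I$ and for functions of $(z,y)$ alone. Cauchy's inequality on polydiscs of radius $\varrho/C$ gives
\begin{equation}\label{eq:cauchy}
|\nabla^{j+2}f|\le C\varrho^{-3/2}\|f\|_j .
\end{equation}
For $j\ge0$ the space $\cH^j$ is an algebra, and $\cH^{-1}$ is a module over it.

A \emph{weight} $w$ is a product of powers of $z$, $e^{-z}$, $t$ and $v$. The space $w\cH^j$ is normed by $\|f/w\|_j$. Since $\nabla\log w$ is bounded with all its $\nabla$-derivatives, one obtains an equivalent norm by dividing each derivative of $f$ by $w$.

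\begin{lemma}\label{lem:trans}
Let $w\in\{1,t\}$, $j\in\{0,1\}$ and $0\le\gamma'<\gamma$. Consider a subinterval of $I$ with ends $r_k$ and $r'$. If $f\in we^{-\gamma z}\cH^{j-1}$ there, and $g\in we^{-\gamma z}\cH^j$ at $r=r'$, then
\[
D_kV=f,\qquad V|_{r=r'}=g
\]
has a unique solution that is holomorphic in $(z,y)$ and continuous for $r\ne r_k$. The map $(f,g)\mapsto V\in we^{-\gamma'z}\cH^j$ has norm $o(1)$.
\end{lemma}

\begin{proof}
The solution is obtained by integrating in $r$ along backward characteristics, which depend holomorphically on their starting points. Differentiating the equation gives
\[
D_k\nabla V=\nabla f-pf+p\,EV,
\]
with $p$ as in \eqref{eq:p}.

List the derivatives of $V$ of order at most $j+1$ by increasing order, and within each order by increasing number of $y$-derivatives. Each derivative $Z$, of order $i$, satisfies
\[
|D_kZ|\le C|z|^{-1}|Z|+C\sum_{l\le i}|\nabla^lf|+C\sum_{Z'\text{ before }Z}|Z'| .
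\]
By \eqref{eq:mono}, the Gronwall factor produced by the first term is at most a power of $|z(s)|$. Now use \eqref{eq:cauchy}, \eqref{eq:int}, the bound $|w(s)|\le C|w(0)|$, and, for the boundary term, the monotonicity of $\varrho$. Induction along the list gives, for some fixed $N$,
\[
|Z|\le C\bigl(\|f\|+\|g\|\bigr)\,|w|\,|z|^Ne^{-\gamma\re z}\times
\begin{cases}1,&i\le j,\\ \varrho^{-1/2},&i=j+1.\end{cases}
\]
Finally, $|z|^Ne^{-(\gamma-\gamma')\re z}=o(1)$ on $\Omega$.
\end{proof}

\subsection{The linear problem}\label{ssec:lin}
Set
\[
\eps=e^{-z/2},\qquad w_0=t,\qquad w_k=te^{-z/8}\quad(k\ge1).
\]
Let $\cV$ be the Banach space of collections $(W,\psi_0,\dots,\psi_m)$ of the following kind. The $\psi_k(z,y)$ are scalar and lie in $\eps\cH^2$. The function $W$ is continuous on $\Omega\times I$, is $C^2$ in $r$ off the integers, and vanishes at $r=r_m$. Its components $W_k=\pi_kW$ satisfy
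\begin{equation}\label{eq:V}
W_k\in w_k\cH^1,\qquad \p W_k\in w_k\cH^0,\qquad \varpi\,\p^2W_k\in w_k\cH^{-1}.
\end{equation}

Let $\cF$ be the normed space of collections $(f_k,g_k,h_k)$ with
\begin{equation}\label{eq:F}
\begin{aligned}
f_k&\in e^{-z/8}w_k\cH^0,&\quad (\varpi/\varpi_k)\,\p f_k&\in e^{-z/8}w_k\cH^{-1},\\
g_k&\in e^{-z/8}w_k\cH^1,& h_k&\in e^{-3z/4}\cH^1 .
\end{aligned}
\end{equation}
Here $f_k$ and $g_k$ take values in the range of $\pi_k$. The $g_k$ are given at $r=2$, for $k\ge1$ only, and the $h_k(z,y)$ are scalar. It is also required that $f_k$ extend continuously to $r=r_k$ for $k\ge1$, and that $f_m=0$ at $r=r_m$. Both spaces carry the sum of the indicated norms.

\begin{proposition}\label{prop:lin}
For data in $\cF$, the system
\begin{equation}\label{eq:lin}
\begin{gathered}
D_0\bigl((3-\eta)W_0\bigr)=f_0,\qquad (E-4)\psi_0=h_0,\\
D_kW_k=f_k,\qquad W_k|_{r=2}=g_k,\qquad (E-\tfrac94)\psi_k=h_k\qquad(k\ge1)
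\end{gathered}
\end{equation}
has a unique solution in $\cV$. The solution operator $\cS:\cF\to\cV$ has norm $o(1)$.
\end{proposition}

\begin{proof}
For $a>0$, the only bounded solution of $(E-a)\psi=h$ is
\begin{equation}\label{eq:psi}
\psi(z,y)=-\int_0^\infty e^{-as}h(z+s,y)\,ds .
\end{equation}
By \eqref{eq:cauchy} and \eqref{eq:int}, this formula maps $e^{-3z/4}\cH^1$ to $\eps\cH^2$ with norm $o(1)$.

Let $V=W_k$ if $k\ge1$, and $V=(3-\eta)W_0$ if $k=0$. The factor $3-\eta$ does not affect \eqref{eq:V}. Apply Lemma~\ref{lem:trans} with $j=1$ and $w=t$ on each side of $r_k$, using the value $0$ at $r_m$ and the value $g_k$ at $2$. This gives $V\in e^{-z/16}w_k\cH^1$. The equation $b_k\p V=f_k-EV$ then gives $\p V\in e^{-z/16}w_k\cH^0$ wherever $\varpi_k\ge\frac12$. For $k=0$ this is everywhere.

For $k\ge1$ and $0<\varpi_k\le\frac12$, one has $\varpi=\varpi_k$, and \eqref{eq:ident} yields
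\[
D_k\Bigl(\frac{\p V}{t(\kappa_k+3\zeta)}\Bigr)=\frac{\p f_k}{t(\kappa_k+3\zeta)} .
\]
Apply Lemma~\ref{lem:trans} with $j=0$, $w=1$ and $r'=r_k\pm\frac12$. It gives $\p V\in w_k\cH^0$. The last bound in \eqref{eq:V} now follows, for every $k$, from
\[
b_k\p^2V=\p f_k-E\p V-(\p c_k)\p V
\]
and the boundedness of $\varpi_k/b_k$. All these bounds carry a factor $o(1)$.

Since $\p V$ is locally bounded, $V$ has one-sided limits at $r_k$, locally uniformly on $\Omega$. For $k\ge1$, each limit solves $EV=f_k|_{r=r_k}$ and tends to zero along horizontal rays. So the two limits agree when $k<m$, and the single limit vanishes when $k=m$.
\end{proof}

\section{Local existence and uniqueness}

\subsection{Reduction to a singular system}
Choose smooth cutoffs $\chi_k(r)$, equal to $1$ near $r_k$ and supported within distance $\frac13$ of it. To an element of $\cV$ associate
\begin{equation}\label{eq:ansatz}
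\Psi=\sum_{k=0}^m\chi_k\psi_k,\qquad x=\Phi=v^3(1-\eta+\Psi),\qquad U=U^+(t,\Phi,y)+W .
\end{equation}
The hypersurface $r=r_k$ will be the front $x=\varphi_k(t,y)$.

Suppose that the element has norm at most $2M$, and that $K$ is large in terms of $M$. Write $F=O_j(w)$ if $F$ is continuous on $\Omega\times I$, and $F$ and $\p F$ are bounded in $w\cH^j$ and $w\cH^{j-1}$ by a constant depending on $M$. These symbols multiply as expected, and they may be substituted in Taylor's formula for a holomorphic function. Since $[\p,\nabla]=(\nabla\sigma_r/\sigma_r)\p$, one has $\nabla O_j(w)=O_{j-1}(w)$ for $j\ge1$. In particular,
\[
W=O_1(t),\qquad v,\ \Psi,\ \p\Psi=O_2(\eps),\qquad t\Psi_t,\ v\Psi_v=O_1(\eps).
\]
Subscripts $t$ and $v$ on $\Psi$ and $\Phi$ refer to the fields \eqref{eq:fields}.

\subsubsection{The leading term}
With $u=v\hat u$ and $t=\eta v^2$, the equation $X=\Phi$ becomes
\begin{equation}\label{eq:cubic}
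\hat u^3-\eta\hat u+vR(v,\eta,\hat u,y)=1-\eta+\Psi,
\end{equation}
with $R$ holomorphic. When $v=\Psi=0$ and $|\eta|\le1$, it has the simple root $\hat u=1$. So it has a root $\hat u=1+O_1(\eps)$, and this root defines $U^+$ for complex $(z,y)$. Now $X_u=v^2(3-\eta+O_1(\eps))$ and $X_y=O_1(v^4)$. Hence, with derivatives taken in the variables $(t,x,y)$,
\begin{equation}\label{eq:prior}
U^+=U_P+v\be+O_1(\eps v),\qquad
U^+_x=\frac{\be+O_1(\eps)}{v^2(3-\eta)},\qquad U^+_y=O_1(1).
\end{equation}

The fields $Y=\p_y+\frac19\sigma_yE$ annihilate $r$. They also annihilate $t$, because $\sigma_y\sigma_z=0$. In the variables $(t,x,y)$ they are $\p_y+\omega\p_x$, where $\omega=Y\Phi=O_1(v^3)$. Evaluate $\lambda_k$ and $\Pi_k$ at $(U,q,\omega)$. By \eqref{eq:normal} and \eqref{eq:prior},
\begin{equation}\label{eq:speeds}
\lambda_0=-v+O_1(\eps v),\qquad \lambda_k=\kappa_k+O_1(v),\qquad \Pi_k=\pi_k+O_1(v).
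\end{equation}

\subsubsection{The interior equations}
Let $T_k=\p_t+\lambda_k\p_x$ in the variables $(t,x,y)$. Subtract the equation for $U^+$ from that for $U$. Since $\pi_k$ is injective on the range of $\Pi_k$, the system \eqref{eq:quasi} is equivalent to
\begin{equation}\label{eq:rows}
\pi_k\Pi_k\bigl(T_kW+B(U,q)\cdot YW+G\bigr)=0,\qquad 0\le k\le m.
\end{equation}
Here, with $q$ suppressed and $D_UA$ evaluated on $P$,
\begin{equation}\label{eq:G}
\begin{aligned}
G&=(A(U)-A(U^+))U^+_x+(B(U)-B(U^+))\cdot U^+_y-H(U)+H(U^+)\\
&=\frac{(D_UA\cdot W)\be}{v^2(3-\eta)}+O_1(\eps tv^{-2}).
\end{aligned}
\end{equation}

One has $\Phi_t=-v+\zeta\,t\Psi_t$ and $\Phi_v=v^2J$, where $J=3-\eta+3\Psi+v\Psi_v$. It follows that
\[
tT_0=t\p_t+\nu_0\,v\p_v,\qquad
\frac{v^3J}{\lambda_k-\Phi_t}\,T_k=v\p_v+\nu_k\,t\p_t\quad(k\ge1),
\]
with the fields \eqref{eq:fields} on the right. By \eqref{eq:speeds} and $\eta\zeta=v$,
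\[
\nu_0=\frac{\eta(\lambda_0+v)/v-t\Psi_t}{J}=O_1(\eps),\qquad
\nu_k=\frac{\zeta J}{\lambda_k-\Phi_t}=\frac{3\zeta}{\kappa_k}+O_1(\eps).
\]
Therefore $\theta_kT_k=E+\mu_k\p$ for certain nonvanishing functions $\theta_k$, and
\begin{equation}\label{eq:mu}
\mu_k=b_k+O_1(\eps),\qquad \theta_0=-3t+O_1(\eps t),\qquad \theta_k=O_1(v^3)\quad(k\ge1).
\end{equation}

Multiply \eqref{eq:rows} by $\theta_k$, and put $N_k=\mu_k\pi_k\Pi_k-b_k\pi_k=O_1(\eps)$. For $k\ge1$ the result is
\begin{equation}\label{eq:slow}
D_kW_k=-N_k\p W+R_k,\qquad R_k=O_0(\eps t).
\end{equation}
The remainder $R_k$ vanishes wherever $W$ and $\nabla W$ do.

For $k=0$, the perturbation formula for a simple eigenvalue and \eqref{eq:normal} give
\[
\pi_0(D_UA\cdot W)\be=(D_U\lambda_0\cdot W)\be=-W_0+O_1(e^{-z/8}t).
\]
The principal part of $\theta_0\pi_0\Pi_0G$ is thus $3\eta W_0/(3-\eta)$. Since $D_0\eta=-3\eta$, the equation becomes
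\begin{equation}\label{eq:fast}
D_0\bigl((3-\eta)W_0\bigr)=-(3-\eta)N_0\p W+R_0,\qquad R_0=O_0(e^{-z/8}t).
\end{equation}
Every derivative on the right of \eqref{eq:slow} and \eqref{eq:fast} has a coefficient that decays exponentially in $z$. This is the counterpart of the condition that Bryant verifies.

Let $f_0$ be the right side of \eqref{eq:fast}. For $k\ge1$, let
\begin{equation}\label{eq:fk}
f_k=-\tilde N_k\p W+R_k,\qquad \tilde N_k=N_k-N_k|_{r=r_k}.
\end{equation}
Integrating $\p_rN_k=\sigma_r\p N_k$ from $r_k$ shows that $\tilde N_k/\varpi_k$ is bounded in $z\eps\cH^0$. Hence $f_k$ is bounded in $\eps t\cH^0$, and
\[
\frac{\varpi}{\varpi_k}\,\p f_k=-\frac{\tilde N_k}{\varpi_k}\,\varpi\p^2W
+\frac{\varpi}{\varpi_k}\bigl(\p R_k-\p N_k\,\p W\bigr)
\]
is bounded in $z\eps t\cH^{-1}$. Also $f_k$ tends to $R_k|_{r=r_k}$ as $r\to r_k$, and this limit is zero if $k=m$. So $f_k$ satisfies the conditions in the definition of $\cF$. The same holds for $f_0$, directly from \eqref{eq:V} and \eqref{eq:fast}.

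\subsubsection{The characteristic fronts}
On $r=r_k$, for $k\ge1$, one has $v^3=\kappa_kt$, $Et=-\frac94t$ and $\varphi_k=\kappa_kt(1+\psi_k)-tv$. Therefore
\[
\p_t\varphi_k=\kappa_k\bigl(1+\psi_k-\tfrac49E\psi_k\bigr)-\tfrac43v .
\]
The characteristic condition $\p_t\varphi_k=\lambda_k$ now reads
\begin{equation}\label{eq:hk}
(E-\tfrac94)\psi_k=h_k:=-\frac9{4\kappa_k}\bigl(\lambda_k-\kappa_k+\tfrac43v\bigr)\Big|_{r=r_k}=O_1(e^{-3z/4}).
\end{equation}
When it holds, $T_k$ is tangent to $r=r_k$, so $\mu_k$ and $N_k$ vanish there. The subtraction in \eqref{eq:fk} then has no effect.

\subsubsection{The shock}
On $r=2$ one has $\eta=1$, $v=e^{-z}=\eps^2$, $t=v^2$ and $\varphi_0=v^3\psi_0$. Equation \eqref{eq:cubic} gives the two roots
\[
u^\pm=v\bigl(\pm1+\tfrac12\psi_0+O_1(v)\bigr),
\]
which define $U^\pm$. Taylor's formula yields
\begin{equation}\label{eq:mean}
\begin{aligned}
\tfrac12(U+U^-)&=U_P+\tfrac12v\psi_0\be+O_1(v^2),\\
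U^+-U^-&=(u^+-u^-)\bigl(\be+O_1(\eps v)\bigr).
\end{aligned}
\end{equation}

Following Lax \cite{La}, let $\langle\,\cdot\,\rangle$ denote the average over the segment from $U^-$ to $U$, and set
\[
\hat A=\langle D_UF^t\rangle^{-1}\langle D_UF^x-\omega\cdot D_UF^y\rangle .
\]
Then \eqref{eq:RH} says that $(\hat A-\p_t\varphi_0)(U-U^-)=0$. The matrix $\hat A$ differs by $O_1(v^2)$ from the value of $A-\omega\cdot B$ at the midpoint. By \eqref{eq:mean}, its simple eigenvalue near zero and the corresponding projection satisfy
\[
\hat\lambda=-\tfrac12v\psi_0+O_1(v^2),\qquad \hat\Pi=\pi_0+O_1(\eps v).
\]
The jump is nonzero, and $\p_t\varphi_0=\frac12v(3\psi_0-E\psi_0)$ is small. So \eqref{eq:RH} is equivalent to the two conditions $\p_t\varphi_0=\hat\lambda$ and $(1-\hat\Pi)(U-U^-)=0$. Since $1-\pi_0$ is injective on the range of $1-\hat\Pi$, these can be written as
\begin{align}
(E-4)\psi_0&=h_0:=-\psi_0-2\hat\lambda/v=O_1(e^{-z}),\label{eq:h0}\\
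W_k&=g_k:=W_k-\pi_k(1-\hat\Pi)(U-U^-)=O_1(\eps t)\qquad(k\ge1).\label{eq:gk}
\end{align}
The last estimate uses \eqref{eq:mean}, together with $(1-\hat\Pi)\be=O_1(\eps v)$ and $\pi_k\hat\Pi=O_1(\eps v)$.

\subsection{Convergence}
Formulae \eqref{eq:fast}, \eqref{eq:fk}, \eqref{eq:hk}, \eqref{eq:h0} and \eqref{eq:gk} define a map $\cN$ from the ball of radius $2M$ in $\cV$ to $\cF$. Its bound is independent of $K$. By construction, an element of this ball is a fixed point of $\cS\cN$ if and only if \eqref{eq:quasi} holds off the integer values of $r$, the fronts $\varphi_k$ are $\lambda_k$-characteristic for $k\ge1$, and \eqref{eq:RH} holds on $\varphi_0$.

\begin{proposition}\label{prop:fix}
For every $M>0$ and all sufficiently large $K$, the map $\cS\cN$ has exactly one fixed point of norm at most $M$. It is real for real $(z,y)$.
\end{proposition}

\begin{proof}
The norm of $\cF$ is a finite sum of suprema of weighted point values of derivatives. Each such value of $\cN$ is holomorphic along complex lines in the ball of radius $2M$. By Cauchy's inequality, $\cN$ is Lipschitz on the ball of radius $M$, with a constant independent of $K$. By Proposition~\ref{prop:lin}, $\cS\cN$ is then a contraction of this ball into itself for large $K$. It commutes with the conjugation $F(z,r,y)\mapsto\overline{F(\bar z,r,\bar y)}$, so its fixed point is real.
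\end{proof}

\begin{remark}[Analyticity in the real variable]\label{rem:CK}
Consider a system $\p_sZ=\mathcal G(s,w,Z,\p_wZ)$, with $\mathcal G$ continuous in the real variable $s$ and holomorphic in the others. Suppose that two solutions are $C^1$ in $s\ge0$, are holomorphic in $w$, and agree at $s=0$. Then they agree near each point of $s=0$. This is the uniqueness part of the abstract Cauchy--Kowalewski theorem \cite{Ni}, applied to the linear system satisfied by their difference.
\end{remark}

\section{Formation of cusps}\label{sec:form}

In this section the fluxes do not depend on $q$, $S=0$, and $x$ and $y$ are periodic. A \emph{plane simple wave} is an analytic periodic function $U_0(x)$ with $U_0'$ in the range of $\Pi_0(U_0,0)$. Hypothesis (H) is assumed along its range.

Put $g=\lambda_0(U_0,0)$. The wave is \emph{nondegenerate} if $g'$ attains its minimum at only one point, and $g'''>0$ there. After a translation and a dilation of spacetime, this point is $0$ and $g'(0)=-1$.

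By \eqref{eq:chain}, a pair $(X,\bar U)$ gives a solution wherever $X_u\ne0$, provided that
\begin{equation}\label{eq:blow}
\begin{gathered}
X_t=\lambda_0,\qquad \Pi_0(\bar U_t+B\cdot\bar U_y)=0,\\
\Pi_k\bigl(X_u(\bar U_t+B\cdot\bar U_y)+(\lambda_k-\lambda_0)\bar U_u\bigr)=0\qquad(k\ge1).
\end{gathered}
\end{equation}
Here $\lambda_k$ and $\Pi_k$ are evaluated at $(\bar U,X_y)$. The simple wave corresponds to $\bar U=U_0(u)$ and $X=X_0:=u+tg(u)$.

\begin{proposition}\label{prop:form}
Let $U_0$ be a nondegenerate plane simple wave. There are $\rho,L>0$ and $t_1>1$ with the following property. Let $Z_0$ be periodic, real for real arguments, holomorphic on
\begin{equation}\label{eq:strip}
|\im x|<2\rho,\qquad|\im y|<2\rho L,
\end{equation}
and sufficiently small there. Then \eqref{eq:blow} has a real-analytic solution for $0\le t\le t_1$, with $X=u$ and $\bar U=U_0+Z_0$ at $t=0$. It tends to $(X_0,U_0)$ in $C^3$ as $\sup|Z_0|\to0$.
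\end{proposition}

\begin{proof}
The slices of $t$ become characteristic when $X_u=0$, so another time function is needed. Let $e_k=(\lambda_k-\lambda_0)(U_0,0)>0$ for $k\ge1$. Choose an analytic periodic $h(u)$ with $|h|\le1$, such that all $e_kh'\ge10$ on a neighborhood of $0$. For small $\alpha>0$ put $\tau=t(1+\alpha h)$.

The region $0\le\tau\le1+2\alpha$ lies in $t\le1+4\alpha$, and it contains a slab $0\le t\le t_1$ with $t_1>1$. In this region $\tau$ increases along $\p_t$. Its derivative along $(1+tg')\p_t+e_k\p_u$ is
\[
(1+tg')(1+\alpha h)+\alpha te_kh'.
\]
This is positive. On the chosen neighborhood of $u=0$, the first term is positive for $t<1$ and at least $-5\alpha$ for $t\ge1$, while the second is at least $10\alpha t$. Elsewhere the first term dominates when $\alpha$ is small.

Thus \eqref{eq:blow} can be solved for the $\tau$-derivatives near the simple wave, the first equation being used to eliminate $X_\tau$ from the others. Put $Z=\bar U-U_0$, $\xi=X-X_0$, $y=L\tilde y$ and $\nabla=(\p_u,\p_{\tilde y})$. Because $U_0$ is independent of $(t,y)$ and $\Pi_kU_0'=0$ for $k\ge1$, the linearization contains no $\xi_u$. The system therefore has the form
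\begin{equation}\label{eq:pert}
Z_\tau+\sum_ka_k\Pi_k(U_0,0)Z_u+\Gamma Z=\cN_1,\qquad \xi_\tau-\Gamma'Z=\cN_2 .
\end{equation}
Here $a_k$, $\Gamma$ and $\Gamma'$ are real and analytic in $(\tau,u)$, and independent of $L$. The term $\cN_2$ is holomorphic in $(Z,\nabla\xi)$. The term $\cN_1$ is affine in $\nabla Z$, with coefficients holomorphic in $(Z,\nabla\xi)$. Both vanish at zero, their differentials there are $O(1/L)$, and their bounds are uniform for $L\ge1$.

Choose $\rho$ small, and $C_1$ with $|\im a_k|\le C_1|\im u|$ for $|\im u|<2\rho$. Define $\cH^j$ as before, with $\tau$ as the real variable, on the set where
\[
\varrho=\rho(1-\tau/3)-e^{C_1\tau}|\im u|-|\im\tilde y|>0 .
\]
Followed backward in $\tau$, the curves $du/d\tau=a_k$ and $u=\text{const}$ increase $\varrho$ at a rate at least $\rho/3$. Along them, $\int\varrho^{-1/2}\,d\tau\le C$ and $\int\varrho^{-3/2}\,d\tau\le C\varrho_0^{-1/2}$.

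Integrate the equations for $\Pi_k(U_0,0)Z$ and its gradient along these curves. Use \eqref{eq:cauchy} for the source, and apply Gronwall's inequality to the supremum of $|Z|+\varrho^{1/2}|\nabla Z|$ over a slice. Then integrate the equation for $\xi$. For given right sides, this solves \eqref{eq:pert} with
\[
\|Z\|_0+\|\xi\|_1\le C\bigl(\sup|Z_0|+\|\cN_1\|_{-1}+\|\cN_2\|_0\bigr),
\]
where $C$ is independent of $L$.

On a ball of small radius $\beta$ in $\cH^0\times\cH^1$, the map $(\cN_1,\cN_2)$ into $\cH^{-1}\times\cH^0$ has Lipschitz constant $O(\beta+1/L)$. For $L$ large and $\beta$ small, the contraction principle gives a solution of norm $O(\sup|Z_0|)$. By Remark~\ref{rem:CK}, it agrees near each slice with the Cauchy--Kowalewski solution, so it is analytic. The convergence in $C^3$ follows from Cauchy's inequalities and the equations.
\end{proof}

\section{Conclusions}

Consider an analytic cusp, normalized as in \eqref{eq:normal}, and a compact set $Q\subset P$. A \emph{sectorial development} near $Q$ is a weak solution of \eqref{eq:law} with the following properties.
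\begin{itemize}
\item It equals the prior solution for $t\le0$. For $t>0$ it equals $U^-$ where $x<\varphi_0$, and $U^+$ where $x>\varphi_m$.
\item Between these fronts it is given by \eqref{eq:ansatz}, for an element of $\cV$ with some choice of $\delta$ and $K$.
\item For $k\ge1$, the front $\varphi_k$ is $\lambda_k$-characteristic.
\end{itemize}

\begin{theorem}\label{thm:unique}
Any two sectorial developments of an analytic cusp agree near $Q$.
\end{theorem}

\begin{proof}
Decreasing $\delta$ or increasing $K$ does not increase norms in $\cV$. So both developments lie in a ball of fixed radius $M$, for a common $\delta$ and all large $K$. The equations hold for real $(z,y)$, and hence on $\Omega$ by analytic continuation. Both developments are therefore fixed points of $\cS\cN$, and Proposition~\ref{prop:fix} applies.
\end{proof}

\begin{theorem}\label{thm:exist}
Every analytic cusp has a sectorial development $U$ near every compact $Q\subset P$. For $t>0$ its fronts are real-analytic, with
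\[
\varphi_0=O(t^2),\qquad \varphi_k=\kappa_k(y)\,t+O(t^{4/3})\quad(k\ge1).
\]
The solution is real-analytic off $P$ and the fronts, and continuous across $\varphi_1,\dots,\varphi_m$. In the wedge it satisfies $U=U^++O(t)$. The front $\varphi_0$ is a Lax shock, with jump
\[
U-U^-=2\sqrt t\,\be+O(t).
\]
\end{theorem}

\begin{proof}
Take the fixed point of Proposition~\ref{prop:fix} with $M=1$, and restrict it to real $(z,y)$. Since $\Phi_v=v^2J>0$, the fronts are ordered, and for small $t>0$ the formulae \eqref{eq:ansatz} parametrize the wedge $\varphi_0\le x\le\varphi_m$ bijectively.

By \eqref{eq:psi}, \eqref{eq:hk} and \eqref{eq:h0}, one has $\psi_0=O(e^{-z})$ and $\psi_k=O(e^{-3z/4})$. This gives the stated orders of the fronts. In particular the shock lies where $U^-$ and $U^+$ are both analytic. The jump is given by \eqref{eq:mean} and $W=O(t)$. On the shock,
\[
\lambda_0(U^-)=\sqrt t+O(t),\qquad \p_t\varphi_0=\hat\lambda=O(t),\qquad \lambda_0(U)=-\sqrt t+O(t),
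\]
and $\lambda_1(U)$ is close to $1$. This proves \eqref{eq:Lax}.

Complete $U$ outside the wedge as in the definition. It is bounded and piecewise classical. It satisfies \eqref{eq:RH} on the shock and is continuous across the other interfaces. So it is a weak solution away from $P$. Since $P$ has codimension two, it can be cut out by functions whose gradients tend to zero in $L^1$. Hence $U$ is a weak solution across $P$ as well.

It remains to prove analyticity in the wedge. By \eqref{eq:mu}, and because $\mu_k=b_k=0$ at $r_k$ for $k\ge1$, one has $|\mu_k-b_k|\le C|z\eps|\varpi_k$. So, by Lemma~\ref{lem:dir}, no $\mu_k$ vanishes on a hypersurface $r=\text{const}$ other than the characteristic fronts. Such a hypersurface is analytic and noncharacteristic, and the trace of $U$ on it is analytic. The Cauchy--Kowalewski theorem gives an analytic solution with this trace. In the variables $(z,r,y)$, Remark~\ref{rem:CK} shows that it equals $U$ on both sides.
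\end{proof}

The last result is stated in terms of initial data alone.

\begin{theorem}\label{thm:data}
In the setting of \S\ref{sec:form}, let $U_0$ be a nondegenerate plane simple wave. For every real periodic $Z_0$ that is holomorphic and sufficiently small on \eqref{eq:strip}, there are times $0<T_*<T^*$ and a weak solution on $[0,T^*)\times\T^d$ with initial value $U_0+Z_0$, such that:
\begin{enumerate}
\item it is real-analytic for $t<T_*$, and its gradient blows up as $t\to T_*$;
\item for $T_*<t<T^*$ it is piecewise real-analytic, and its discontinuities form a nonempty Lax shock, as described in Theorem~\ref{thm:exist}.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $(X,\bar U)$ from Proposition~\ref{prop:form}. For the simple wave, the Jacobian of $(X_u,X_{uu})$ with respect to $(t,u)$ at $(1,0)$ is $\operatorname{diag}(-1,g'''(0))$. So, for small $Z_0$, the equations $X_u=X_{uu}=0$ have a unique nearby solution $(T(y),u(y))$. It is analytic and $C^1$-close to $(1,0)$. Along it $X_{uuu}>0>X_{tu}$ and $\bar U_u\ne0$.

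Translate $t$, $u$ and $x$ by their values on this locus. The translations have small gradients, so (H) persists, as in \S\ref{ssec:norm}. The result is an analytic cusp along $P\cong\T^{d-1}$. Apply Theorem~\ref{thm:exist} with $Q=P$.

Let $T_*=\min T$, and take $T^*$ slightly larger. For $t\le T^*$, the function $X_u$ is positive outside a small neighborhood of $(t,u)=(1,0)$. Inside that neighborhood it is strictly convex in $u$ and strictly decreasing in $t$, and its minimum over $u$ vanishes at $t=T(y)$. Thus $X(t,\cdot,y)$ is a diffeomorphism for $t<\min(T(y),T^*)$. Since $U_x=\bar U_u/X_u$, this proves (1).

As $T^*\to T_*$, the part of the wedge with $t<T^*$ shrinks into any given neighborhood of $P$. So does the set where the prior solution is multivalued. Hence, for $T^*$ close to $T_*$, the development near $P$ and the prior solution elsewhere fit together to a weak solution. At time $t$ its shock lies over the nonempty set $\{y:T(y)<t\}$.
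\end{proof}

Nondegenerate simple waves of small amplitude exist near every state at which (H) holds and $\lambda_0$ is genuinely nonlinear. Indeed, $\lambda_0$ is then a parameter along the integral curve of its eigenvector, so $g$ may be taken to be a constant plus a small sine wave.

\begin{example}[Magnetohydrodynamics]
Consider the eight conservation laws of ideal magnetohydrodynamics for a polytropic gas. In the direction $x$ the speeds are $0$ and
\[
\mathsf u,\qquad \mathsf u\pm c_s,\qquad \mathsf u\pm c_a,\qquad \mathsf u\pm c_f,
\]
where $\mathsf u$ is the normal velocity. The speed $0$ comes from the normal magnetic field, whose flux vanishes. If the field is neither parallel nor perpendicular to the $x$-axis, then $0<c_s<c_a<c_f$. In a Galilean frame with $c_a<\mathsf u<c_f$, all eight speeds are distinct. The smallest is the genuinely nonlinear fast speed. So Theorem~\ref{thm:data} produces fast magnetosonic shocks from analytic data with no symmetry. The divergence of the magnetic field is constant in time for every weak solution, so the constraint that it vanish is preserved.
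\end{example}

\begin{example}[Elastodynamics]
In three dimensions, consider the system $\mathsf F_t=\nabla\mathsf v$, $\mathsf v_t=\operatorname{div}D\mathsf W(\mathsf F)$, with $\mathsf W$ analytic. Its speeds are $0$, with multiplicity six, and the square roots, with both signs, of the eigenvalues of the acoustic tensor. Hypothesis (H) holds when these eigenvalues are positive and distinct. The theorems then apply wherever the largest speed is genuinely nonlinear.
\end{example}

\end{document}
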